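# Positive isotropic curvature in families and with symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Closed manifolds with positive isotropic curvature (PIC) have been classified up to diffeomorphism. We strengthen this to a statement about the metrics and their symmetries. In every dimension $n\ge4$, every compact family of PIC metrics can be deformed through PIC metrics to a family of locally conformally flat metrics, equivariantly for any compact group. We deduce the weak homotopy type of the space of PIC metrics when the fundamental group is virtually cyclic; for $S^n$ it is $\mathrm{Diff}(S^n)/O(n+1)$. We also prove the connected sum decomposition equivariantly, and for finite quotient orbifolds with arbitrary singular sets.

## 1. Introduction

A Riemannian manifold of dimension $n\geq4$ is PIC if
$$I(e)=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0$$
for every orthonormal four-frame $e$. We call a metric *standard* if it is locally isometric to the unit sphere $S^n$ or to the unit cylinder $S^{n-1}\times\mathbb R$. LCF means locally conformally flat.

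### Previous results

A closed PIC manifold is diffeomorphic to a connected sum of manifolds with standard metrics.

- For $n=4$ this is due to Hamilton, Chen–Zhu and Chen–Tang–Zhu [Ha, CZ, CTZ].
- For $n\ge12$ it is due to Brendle [B] when there are no nontrivial incompressible space forms, and to Huang [Hu1] in general.
- These proofs need $n\ge12$ only for a pinching estimate. That estimate was extended to $n\ge9$ by Chen [Ch], to $n=8$ by Cho [Cho], and to all $n\ge5$ by Brendle–Tsiamis [BT]. Chow–Wang [CW] gave another approach for $n=5,6$.

For $n\ge5$ the orbifold version is known for isolated singularities [Hu1]; for $n=4$ see [Hu2].

Much less is known about the metrics themselves. Chen and X.-T. Huang [CH] proved that the moduli space of PIC metrics is path-connected for certain four-manifolds. Haslhofer [Has] suggested that Bamler and Kleiner's work on positive scalar curvature in dimension three [BK2] should have a PIC analogue.

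### New results

Let $M$ be a closed connected manifold of dimension $n\ge4$. Let $G$ be a compact Lie group, possibly trivial, acting smoothly on $M$. Write $\mathcal P^G(M)$ and $\mathcal S^G(M)$ for the spaces of $G$-invariant PIC metrics and $G$-invariant standard metrics, with the $C^\infty$ topology.

**Theorem A.** *Let $(g_s)_{s\in K}$ be a continuous family in $\mathcal P^G(M)$, where $K$ is a compact metric space. There is a continuous family $g_{s,\mu}\in\mathcal P^G(M)$, $\mu\in[0,1]$, such that $g_{s,0}=g_s$ and every $g_{s,1}$ is LCF. If $g_s$ is standard, then $g_{s,\mu}$ is LCF for all $\mu$.*

**Theorem B.** *If $\pi_1(M)$ is finite or virtually $\mathbb Z$, then the inclusion $\mathcal S^G(M)\to\mathcal P^G(M)$ is a weak homotopy equivalence.*

For any other fundamental group there are no standard metrics.

A *neck system* in a closed $G$-orbifold is a finite invariant family of disjoint necks $S^{n-1}/\Gamma_i\times[-1,1]$, with $\Gamma_i\subset O(n)$ finite, on whose union $G$ acts by isometries of the product metrics. *Surgery* cuts along the middle slices and attaches the cones $D^n/\Gamma_i$, with the linear actions. The orbifold is *$G$-standard* if surgery on some neck system yields an orbifold with a $G$-invariant standard metric. It is then an equivariant orbifold connected sum of spherical and cylindrical pieces with isometric actions.

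**Theorem C.** *If $\mathcal P^G(M)\neq\emptyset$, then $M$ is $G$-standard. So is $M/H$ for every finite normal subgroup $H\subset G$, whether or not $H$ acts freely.*

For trivial $G$ this is the kind of decomposition from which Huang deduces his classification. Taking $H=G$ gives it for every closed PIC orbifold that is finitely covered by a manifold, with no restriction on the singular set.

**Corollary D.**

1. *$\mathcal P(S^n)$ is weakly equivalent to $\mathrm{Diff}(S^n)/O(n+1)$. For $n\ge5$ its components correspond bijectively to the group $\Theta_{n+1}$ of homotopy spheres. For example, $\mathcal P(S^6)$ has exactly 28 components.*
2. *A smooth $S^n$-bundle over a closed manifold with a fibrewise PIC metric is the sphere bundle of a vector bundle.*
3. *A compact group action on $S^n$ that preserves a PIC metric is smoothly conjugate to a linear action.*
4. *If $\pi_1(M)$ is finite, then $\mathcal P(M)/\mathrm{Diff}(M)$ is empty or path-connected.*

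Part 2 was proved for quarter-pinched fibres in [FGKO].

### Inputs and credit

The analytic input is the known theory of singular Ricci flow, stated in Theorem 3.1. For $5\le n\le11$ it rests on [BT]. Huang's theorem is used only to know that $\pi_1(M)$ is virtually torsion-free. This is automatic in Theorem B and Corollary D.

The strategy comes from [BK2]: round the high-curvature part of a family of singular flows, then deform conformal classes by induction backwards in time. Spherical structures, conformal normal coordinates and cylindrical boundary conditions are also borrowed from there. Backward induction for a single metric goes back to Marques [Ma], and conformal PIC necks to Micallef–Wang [MW]. Our main new device is Lemma 2.3, an equivariant local deformation that preserves rotational symmetry wherever it is already present. It lets cutoff functions replace the partial homotopies of [BK2].

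## 2. Conformal tools

Let $g_E$ denote the Euclidean metric.

**Lemma 2.1.** *The positive functions $\varphi$ for which $\varphi^2g$ is PIC form a convex cone. This cone is closed under averaging over a compact group of isometries of $g$.*

*Proof.* If the frame $e$ spans the four-plane $\pi$, the conformal change formula gives
$$\varphi^3I_{\varphi^2g}(e/\varphi)=I_g(e)\,\varphi-2\operatorname{tr}_\pi\nabla^2\varphi-4\,\big|d\varphi|_{\pi^\perp}\big|^2/\varphi .$$
The right side is concave and homogeneous of degree one in $\varphi$. ∎

**Lemma 2.2.** *Let $\varphi^2g_E$ be PIC on a punctured neighbourhood of $0$. Suppose either that it extends to a PIC metric across $0$, or that $|x|\varphi$ tends to a positive constant in $C^2$ of the cylinder metric $|x|^{-2}g_E$. By changing $\varphi$ in an arbitrarily small punctured neighbourhood, we can obtain a PIC metric equal to $|x|^{-2}g_E$ near $0$. We can also obtain a PIC metric that is smooth across $0$.*

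*Proof.* In the first case, add $\varepsilon\xi/|x|$ to $\varphi$, where $\xi$ is a cutoff equal to $1$ near $0$. For small $\varepsilon$ the result is PIC, by Lemma 2.1 near $0$ and by openness elsewhere. This reduces us to the second case.

Far out on the end, cut $|x|\varphi$ off to its limit, and then vary it slowly to $1$. Up to scale the metric stays locally $C^2$-close to the cylinder, so it stays PIC.

To fill in the puncture, use a cap $du^2+\rho(u)^2g_{S^{n-1}}$ with $\rho$ concave, $\rho=\sin u$ near $0$, and $\rho=1$ for large $u$. Its tangential curvatures are positive and its radial curvatures are nonnegative, so it is PIC. It is radially conformal to $\mathbb R^n$, and a dilation moves its non-cylindrical part as close to $0$ as we wish. ∎

### Spherical structures

A *spherical structure* on an open set consists of a discrete set of *tips*, a foliation of the complement by compact hypersurfaces, and a metric of curvature $1$ on each leaf. We require *adapted charts*: a tip has a neighbourhood isomorphic to a ball with its concentric spheres, and a leaf has a neighbourhood finitely covered by a product of $S^{n-1}$ with an interval, with coordinate $\ell$. A set is *saturated* if it is a union of leaves and tips.

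The vector fields preserving the structure are those of the form $a(\ell)\partial_\ell+J(\ell)$ with $J(\ell)\in\mathfrak{so}(n)$. They may be multiplied by functions that are constant on leaves.

A conformal class $c$ is *compatible* if, away from the tips, it contains a metric $c_{\rm cyl}$ that induces the leaf metrics and whose unit normal along each leaf has the form $a\partial_\ell+J$ with $a\in\mathbb R$, $J\in\mathfrak{so}(n)$. **This is a condition along each leaf separately.** A metric is compatible if it equals $\rho^2c_{\rm cyl}$ with $\rho$ constant on leaves.

Flowing along the normal shows that $c_{\rm cyl}$ is locally the unit cylinder. So compatible classes are LCF, and compatible metrics are locally warped products $du^2+\rho(u)^2g_{S^{n-1}}$.

In an adapted chart at a tip, the determinant of $c_{\rm cyl}$ is radial, so the representative of $c$ with determinant one is compatible. The normal trajectories of a compatible metric are geodesics into the tip. Hence its normal coordinates are adapted, and it is rotationally symmetric in them. After a radial change of coordinates, $c_{\rm cyl}=|x|^{-2}g_E$, so Lemma 2.2 applies.

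**Lemma 2.3 (straightening).** *Let $D\subset\mathbb R^n$ be a closed ball about $0$, and let $\mathcal C$ be a compact $O(n)$-invariant set of conformal classes on $D$. For each small $\varepsilon>0$ there is an $O(n)$-equivariant deformation $c^\lambda$, $\lambda\in[0,1]$, of the classes $c=c^0\in\mathcal C$. It is supported in $\frac12D$, preserves smooth or continuous dependence on parameters, and has these properties:*

*(a) $c^1=[g_E]$ on $\{|x|\le\varepsilon^2\}$.*

*(b) If $c$ is compatible with the concentric spheres, so is every $c^\lambda$. If $c$ is LCF, so is every $c^\lambda$.*

*(c) Given a compact set of PIC metrics $h$ with $[h]\in\mathcal C$, for all sufficiently small $\varepsilon$ each $[h]^\lambda$ contains a PIC metric equal to $h$ outside $\frac12D$.*

*Proof.* **Coordinates.** Let $\gamma\in c$ have determinant one, and let $S$ be its Schouten tensor. Consider the conformal geodesic equations [FS] for a curve $x$ with velocity $v$ and a one-form $b$ along it:
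$$\nabla_vv+2b(v)v-|v|^2b^\sharp=0,\qquad \nabla_vb-b(v)b+\tfrac12|b|^2v^\flat=S(v,\cdot).$$
They are invariant under $(\gamma,b)\mapsto(e^{2w}\gamma,b-dw)$. Let $E(v_0)=x(1)$ for the initial data $x=0$, $v=v_0$, $b=0$, and put $\psi=E\circ\gamma(0)^{-1/2}$.

The map $E$ agrees with $\exp_0$ to second order. So $\psi^*c$ has a representative $g_E+O(|x|^2)$.

If $c$ is LCF, then near $0$ it contains a flat metric with the same 1-jet at $0$ as $\gamma$. By invariance, $E$ is the exponential map of that metric, so $\psi^*c=[g_E]$.

If $c$ is compatible, then $\gamma(0)=g_E$, and $\exp_0^{-1}\circ E$ commutes with $O(n)$. So $\psi$ preserves the spherical structure.

**First half of the deformation.** Join the identity to the germ $\psi$ by the maps $\gamma(0)^{-\theta/2}$ followed by the maps $\theta^{-1}\psi(\theta x)$, with $0\le\theta\le1$ in each case. Multiply the generating vector fields by a fixed radial cutoff of small support, and pull $c$ back by the resulting isotopy. The final diffeomorphism equals $\psi$ on a ball independent of $c$. For compatible $c$ all these fields preserve the structure. So (b) and (c) hold during this half.

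**Second half.** The representative of determinant one now satisfies $\gamma=g_E+O(|x|^2)$, and it equals $g_E$ near $0$ in the LCF case. Choose a radial cutoff $\xi$ equal to $1$ for $|x|\le\varepsilon^2$ and to $0$ for $|x|\ge\varepsilon$, with
$$|x||d\xi|+|x|^2|\nabla^2\xi|=O(1/|\log\varepsilon|).$$
For $0\le\theta\le1$ put $\tau=1-\theta\xi$, and take the class of the matrix-valued function
$$\tilde\gamma(x)=\gamma(\tau(x)x).$$
This gives (a). Compatibility is preserved when $\tau$ is constant, hence also for radial $\tau$, since it is a condition on each leaf. In the LCF case nothing changes. This gives (b).

For (c), write the pulled-back metric as $h=e^{2w}\gamma$. Choose a metric $h_0=e^{2w_0}g_E$ of curvature $1$ such that $w_0$ and $w$ have the same 1-jet at $0$. Put $\tilde w=w_0+\tau^2(w-w_0)$. On $|x|\le\varepsilon$, the 2-jet of $e^{2\tilde w}\tilde\gamma$ is
$$\tau^2j^2h(0)+(1-\tau^2)j^2h_0(0)+o(1),$$
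uniformly as $\varepsilon\to0$. For a fixed 1-jet, curvature is affine in the second derivatives. The PIC cone is open and convex, so (c) follows. ∎

## 3. Families of singular Ricci flows

By the classification, $\pi_1(M)$ is finitely generated and virtually free. It therefore has a torsion-free characteristic subgroup of finite index. Replace $M$ by the corresponding cover, and $G$ by the compact group of all lifts of its elements. Invariant objects on the cover descend. **Until Section 6 we assume that $\pi_1(M)$ is torsion-free.** In particular, $M$ contains no nontrivial incompressible space forms.

A Ricci flow spacetime is an $(n+1)$-manifold with a time function $t$, a vector field $\partial_t$ with $\partial_tt=1$, and metrics $g$ on the time slices with $\mathcal L_{\partial_t}g=-2\,\mathrm{Ric}$. We use singular Ricci flows in the sense of [KL, Has]. The scalar curvature is denoted $R$.

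**Theorem 3.1 (known).** *Let $(g_s)_{s\in K}$ be a compact family of PIC metrics on $M$.*

*(a) Each $g_s$ is the initial slice of a singular Ricci flow $\mathcal M^s$. Its slices are PIC, and are empty after a time independent of $s$. The function $R$ is proper on $\mathcal M^s$.*

*(b) Let $y_i\in\mathcal M^{s_i}$ with $R(y_i)\to\infty$. The slices through $y_i$, pointed there and rescaled to $R(y_i)=1$, subconverge smoothly to a slice of a $\kappa$-solution.*

*(c) An isometry between the initial slices of two singular Ricci flows extends uniquely to an isomorphism of the flows.*

*(d) If $s_i\to s$, there are time-preserving diffeomorphisms $\phi_i$ from open subsets of $\mathcal M^s$ to open subsets of $\mathcal M^{s_i}$, equal to the identity at time $0$. Their domains and images contain $\{R\le\Lambda_i\}$ with $\Lambda_i\to\infty$, and $\phi_i^*g\to g$, $\phi_i^*\partial_t\to\partial_t$ in $C^\infty_{\rm loc}$.*

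The flows in (a) are limits of the flows with surgery of [CZ, B, BT] as the surgery scale tends to zero; see [KL] and [Has, Corollary 1.2 and the text following it]. Part (b) is their canonical neighbourhood property. It is uniform in $s$ because the constants of the surgery construction depend on the initial metric only through bounds on its geometry and a pinching set, and one pinching set serves any compact set of PIC curvature tensors [B, Theorem 1.2]. Parts (c) and (d) are [Has, Theorems 1.1 and 1.3], which extend [BK1].

We call the limits in (b) *models*. We use the following facts from [BN] and [BDNS, §§1–2].

- A model is a finite quotient of a slice of the round sphere, the cylinder, the Bryant soliton or Perelman's rotationally symmetric oval. The normalized pointed slices of these four solutions form a compact set.
- All models are PIC, and all but the cylindrical ones have positive sectional curvature. On non-round models the $O(n)$-orbits define a spherical structure.
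- On the Bryant soliton and on sufficiently long ovals, the tips are exactly the critical points of $R$ at which $\mathrm{Ric}>\frac{R}{2n}g$. They are nondegenerate.
- In a non-round model, a point whose *normalized distance* $R(p)^{1/2}d(p,\cdot)$ from every tip $p$ is large enough is the centre of an arbitrarily precise neck, or quotient of a neck.

It follows by compactness that the orbit radius $f$ and the unit vectors $e$ tangent to orbits satisfy
$$f^2R\le C_n,\qquad \mathrm{Ric}(e,e)\ge R/C_n, \tag{3.1}$$
and that $f^2R$ is small only at small normalized distance from a tip.

**Lemma 3.2.** *The set $Y=\bigsqcup_s\mathcal M^s$ is a locally compact metrizable space, with charts that are products of open sets in $K$ and in $\mathbb R^n\times[0,\infty)$. The transition maps and the coefficients of $g$ and $\partial_t$ depend continuously on $s$ in $C^\infty$. The function $R$ is proper on $Y$, and $G$ acts continuously.*

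*Proof.* By (c), $\mathcal M^s$ is connected and carries a $G$-action. A *route* consists of a basis of a tangent space of $M$ and a finite list of instructions of two kinds:

- carry the basis along $\partial_t$ for a given positive or negative time;
- parallel transport it for unit time along the geodesic in the slice whose initial velocity has given coordinates in the basis.

Every point of $\mathcal M^s$ is the end of a route. The final basis, the exponential map and the flow of $\partial_t$ give a chart there.

By (d) and continuous dependence for ODEs, the same route gives a chart for all nearby parameters. When $s_i\to s$, these charts composed with $\phi_i^{-1}$ converge smoothly to the chart for $s$. Hence overlaps are open and the stated continuity holds. Moreover $y_i\to y$ if and only if $\phi_i^{-1}(y_i)\to y$. This gives the Hausdorff property and, with (d), properness of $R$. So $Y$ is $\sigma$-compact, hence metrizable. Finally, $G$ acts on routes by changing the initial basis. ∎

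From now on, "smooth" means smooth in all variables other than $s$, with all derivatives continuous in $s$. Subscripts $t$ and $(s,t)$ denote the parts of a subset of $Y$ over those values. A *component* is a connected component of a slice $Y_{s,t}$. Spherical structures on open subsets of $Y$ are given slice by slice, with adapted charts that are smooth in this sense.

## 4. Rounding

**Proposition 4.1.** *There are a constant $\Lambda$ and the following $G$-invariant data:*

- *open sets $U,V\subset Y$ and a set $V_1\subset V$ closed in $Y$;*
- *a spherical structure on $U$ and a function $f\ge0$ on $U$ with $f^2$ smooth;*
- *PIC metrics $g'$ on the slices and a vector field $X$ with $Xt=1$;*
- *a smooth proper function $\sigma:Y\to(0,\infty)$.*

*With $W=Y\setminus\operatorname{int}V_1$, they satisfy:*

1. *$U\cup V$ misses time $0$, where $g'=g_s$. If $g_s$ is standard, then $g'=g$ on $\mathcal M^s$.*
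2. *$V$, $V_1$ and $\operatorname{int}V_1$ are unions of compact components. On $V$, the metric $g'$ has constant curvature and the flow of $X$ preserves $[g']$. The forward flow preserves $V_1$.*
3. *$U$ contains $W\cap\{\sigma\ge5\Lambda\}$, and contains every component in $V$ that it meets. On $U$:*
   - *$g'=\rho^2[g']_{\rm cyl}$ is compatible, and $\rho^2\sigma$ and $\rho^2|\mathrm{Rm}_{g'}|$ are bounded;*
   - *$\sigma$ and $f$ are constant on leaves, and $\rho/2\le f\le2\rho$;*
   - *$X$ preserves the structure, and $Xf<0$ away from tips.*
4. *For some $r_0>0$, the set $W\cap\{5\Lambda\le\sigma\le9\Lambda,\ f\le r_0\}$ is a disjoint union of discs $D_{r_0}(p)$ about tips. On each disc $\sigma$ is constant, and there is a distinguished adapted chart, determined up to $O(n)$, with $|x|=f$.*

*Proof.* We first choose dimensional constants $v_0,a,A$, then a small $\delta$, then a large $\Lambda$. All estimates are scale invariant. Near a point modelled on a quotient we work on the corresponding finite cover. Steps 1–3 commute with isometries, so they descend and are $G$-equivariant.

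We need a canonical way to round an almost round metric $h$ on $S^m$. Take an $L^2$-orthonormal basis of eigenfunctions for the $m+1$ smallest positive eigenvalues. It defines a map $u:S^m\to\mathbb R^{m+1}$, and $u/|u|$ is a diffeomorphism onto the unit sphere. Let $\mathrm{Rd}(h)$ be the pulled-back metric. It is independent of the basis and smooth in $h$. It is a multiple of $h$ when $h$ is round.

**Step 0: almost round components.** For a component $C$, let $\omega(C)=\sup_C|\mathrm{Rm}^\circ|/R$, where $\mathrm{Rm}^\circ$ is the curvature tensor minus its constant-curvature part.

Suppose $\omega(C)\le7\delta$ and $\sup_CR\ge\Lambda/4$. By Theorem 3.1(b), $C$ is then compact and as close as we wish to a spherical space form. In particular, such components have bounded normalized diameter, so their limits in $Y$ are again compact components. Near one of them, $Y$ is a product over an open subset of $K\times\mathbb R$, and $\omega$ is continuous. Put
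$$V=\{\omega<5\delta,\ \inf\nolimits_CR>\Lambda\},\qquad V_1=\{\omega\le4\delta,\ \inf\nolimits_CR\ge2\Lambda\}.$$
Then $V$ is open and $V_1$ is closed. The set $V_1$ is forward invariant, because Ricci flow preserves lower bounds on $R$, and preserves $|\mathrm{Rm}^\circ|\le4\delta R$ for small $\delta$ [Hk, §3].

Steps 1–3 take place within bounded normalized distance of $\{R>\Lambda/2,\ \omega>\delta/2\}$. For fixed $\delta$, every limit there as $\Lambda\to\infty$ is a non-round model.

**Step 1: tips.** Let $v(C)=\int_CR^{n/2}$. This is infinite on noncompact models. Choose $v_0$ so large that ovals with $v\ge v_0/2$ are sufficiently long in the sense of Section 3.

If $v(C)\ge v_0$, take as candidate tips the critical points of $R$ with $\mathrm{Ric}>\frac R{2n}g$.

If $v(C)\le2v_0$, the universal cover of $C$ is close to a member of a compact family of non-round ovals. On these the Killing algebra is $\mathfrak{so}(n)$, since any further Killing field would move a tip and force the metric to be homogeneous and round. Let $\mathcal D Z=\mathcal L_Zg$. The first $n(n-1)/2$ eigenvalues of the elliptic operator $\mathcal D^*\mathcal D$ on the cover are then separated from the rest. For an orthonormal basis $Z_i$ of the corresponding eigenfields, consider $\sum|Z_i|^2$. On an oval this is a multiple of $f^2$. As $f$ is strictly concave in arclength, its local minima are exactly the two tips, and they are nondegenerate. Take the local minima of $\sum|Z_i|^2$ as candidate tips.

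When $v_0\le v(C)\le2v_0$, the two kinds of candidates pair off and are close. Interpolate along the short geodesics joining them, using a fixed cutoff function of $v(C)$. This defines the tips smoothly.

Let $a$ be small. In normal coordinates at each tip, average $g$ over $O(n)$. Using a fixed radial cutoff, form a metric $g_1$ equal to this average within normalized distance $a$, and equal to $g$ beyond $2a$.

**Step 2: leaves.** Choose $A$ so that points at normalized distance at least $A/2$ from all tips lie in very precise necks. These carry Hamilton's foliation by constant mean curvature (CMC) spheres [Ha]. It is unique near the cross-sections and depends smoothly on the metric.

Let $p$ be a tip, and let $B_p$ be its ball of normalized radius $4A$. On $B_p$ put $\ell_p=d_p=d(p,\cdot)$, unless a second tip $q$ lies within normalized distance $100A$. In that case the model is an oval. With $L=d(p,q)$, put
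$$\ell_p=b\,d_p+(1-b)(L-d_q),\qquad b=b_0\big((d_q-d_p)/L\big),$$
where $b_0$ is a fixed cutoff with $b_0=1$ on $[\frac13,\infty)$ and $b_0(x)+b_0(-x)=1$. Then $\ell_p+\ell_q=L$, and $\ell_p=d_p$ where $d_p\le L/3$. So the two definitions agree on $B_p$ once the normalized distance to $q$ is at least $12A$.

Let $\bar\ell_p$ be the average of $\ell_p$ over the CMC leaves. Let
$$\zeta=\prod_p\zeta_0\big(R(p)^{1/2}d_p/A\big),$$
where $\zeta_0=0$ on $[0,2]$ and $\zeta_0=1$ on $[3,\infty)$. Our leaves are the CMC leaves where $\zeta=1$, and elsewhere the level sets of $(1-\zeta)\ell_p+\zeta\bar\ell_p$.

On a model this function is $d_p$, and the leaves are the orbits. So for large $\Lambda$ we obtain a foliation by almost round leaves, which are geodesic spheres near the tips. Give each leaf $\Sigma$ the metric $\mathrm{Rd}(g_1|_\Sigma)$. A smooth family of round metrics on a sphere is locally trivial, via exponential maps, and near a tip the normal coordinates are adapted. So this is a spherical structure.

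**Step 3: metric and time vector field.** Let $f^{n-1}$ be the ratio of the $g_1$-area of a leaf to its area in the leaf metric. Along each leaf, project the $g_1$-unit normal, in $L^2(g_1)$, to the finite-dimensional space of restrictions of structure-preserving fields. Let $\bar g$ be the compatible metric with this unit normal and with radius $f$. Near tips, $\bar g=g_1$.

Similarly, project $\partial_t$ along each leaf to the affine space of restrictions of structure-preserving spacetime fields with $dt=1$. Call the result $\bar X$.

To see that $\bar X$ is smooth at tips, use normal coordinates moving with the tip, and let $Z$ be the spatial part of $\partial_t$. The spatial part of $\bar X$ is $N(|x|)x$, where $N(u)$ is the component in $\mathbb R\,\mathrm{Id}\oplus\mathfrak{so}(n)$ of
$$\frac nu\int_{S^{n-1}}Z(u\theta)\otimes\theta\,d\theta$$
and $d\theta$ has total mass one. This is a smooth even function of $u$.

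On a model flow these constructions return $g$ and $\partial_t$. They use only spectral projections with a gap, nondegenerate critical points, exponential maps, the CMC foliation and integration. So they depend smoothly on the metric. They are also local, apart from $v(C)$, which converges when the limit is compact and tends to infinity otherwise. Time derivatives of the input converge because $\mathcal L_{\partial_t}g=-2\,\mathrm{Ric}$. By Theorem 3.1(b), therefore,
$$\bar g-g\to0,\qquad \mathcal L_{\bar X}\bar g+2\,\mathrm{Ric}\to0\qquad(\Lambda\to\infty), \tag{4.1}$$
uniformly and with all spatial derivatives. For a unit vector $e$ tangent to a leaf, $(\mathcal L_{\bar X}\bar g)(e,e)=\bar X\log f^2$. So (3.1) gives
$$\bar X\log f^2\le-R/C_n. \tag{4.2}$$

Let $\bar\sigma$ be the leaf average of $R$, modified by a radial cutoff to equal $R(p)$ within normalized distance $a$ of each tip $p$. For small $a$, it is within $10\%$ of $R$.

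**Step 4: cutting off.** Let $\beta=\beta_1(\bar\sigma/\Lambda)\beta_2$. Here $\beta_1$ increases from $0$ to $1$ on $[1,2]$. The function $\beta_2$ is smooth and constant on components, with $\beta_2=0$ where $\omega\le\delta$ and $\beta_2=1$ where $\omega\ge2\delta$. It exists by Step 0, and averaging makes it $G$-invariant. Put
$$g_2=g+\beta(\bar g-g),\qquad X_2=\partial_t+\beta(\bar X-\partial_t),\qquad\sigma=R+\beta(\bar\sigma-R).$$
Let $U$ be the union of $\{\sigma>4\Lambda,\ \omega>2\delta\}$ with the components in $V$ that meet this set.

Choose an invariant cutoff $\alpha$ that is constant on components, equal to $1$ on $V$, and supported in $\{\omega<6\delta,\ \inf_CR>\Lambda/2\}$. On that set let $\hat g=\mathrm{Rd}(g_2)$, and let $g_3$ be its multiple with the same volume as $g_2$. On the universal cover of each component there is a unique field $Z$, orthogonal to the Killing fields of $\hat g$, with $\mathcal L_{X_2+Z}\hat g=0$. By uniqueness it descends. Put
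$$g'=g_2+\alpha(g_3-g_2),\qquad X=X_2+\alpha Z.$$
For small $\delta$ and large $\Lambda$, the metric $g'$ is $C^2$-close to $g$ wherever they differ, so it is PIC. Property 2 holds. Property 1 holds because the construction fixes round and cylindrical flows.

We check property 3. If $\sigma\ge5\Lambda$ at a point and $\omega<4\delta$, then the point lies in $\operatorname{int}V_1$. This gives the inclusion. Where $\alpha=0$, the remaining claims follow from (3.1), (4.1) and (4.2).

Now consider a component in $\operatorname{supp}\alpha$ that meets $U$. On it and on nearby components, $\beta\equiv1$. So on the universal cover $g_2$ has an isometric $O(n)$-action whose orbits are the leaves. The metrics $\hat g$ and $g'$ inherit this symmetry, and are therefore compatible.

Normal coordinates of $\hat g$ at a tip give a structure-preserving solution $Z_0$ of the equation for $Z$. This field is invariant under $-\mathrm{Id}\in O(n)$. Its projection to the Killing algebra $\mathfrak{so}(n+1)$ is also invariant, so it lies in $\mathfrak{so}(n)$. Hence $Z$ preserves the structure.

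By (4.1), $\mathcal L_{X_2}g_2$ is nearly a constant multiple of $g_2$ on this component. So $\mathcal L_{X_2}\hat g$ and $Z$ are as small as we wish in $C^1$, and (4.2) gives $Xf<0$.

Finally, property 4 holds because $f^2R$ is small only within normalized distance $a$ of a tip. For the chart, take normal coordinates reparametrized radially by $f$. ∎

## 5. Backward induction

For $0<r<r_0/10$ put
$$T=W\cap\{\sigma\ge8\Lambda,\ f\le r\},\qquad T^+=W\cap\{\sigma\ge7\Lambda,\ f\le r\}.$$
Call a closed saturated set $B\subset W_t\cap U$ *thin* if $W_t\setminus B$ is relatively compact in $Y$. Since $f^2\sigma$ is bounded, $W\setminus T$ is relatively compact. So $T_t$ and $T_t^+$ are thin. By Proposition 4.1(4), they differ by a union of discs $D_r(p)$.

Let $c$ be a conformal class on $Y_{s,t}$ that is compatible near a thin set $B$. A *$B$-metric* for $c$ is a PIC metric in $c$, defined on $W_{s,t}$ minus the tips in $B$, that equals $c_{\rm cyl}$ near $B$. We do not require $B$-metrics to be invariant or to depend continuously on parameters.

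**Lemma 5.1.**

*(a) If $B\subset B'$ are thin and $c$ has a $B'$-metric, then it has a $B$-metric.*

*(b) Let $c_{s,\mu}$ be a family that is compatible on a fixed neighbourhood of $B$. Suppose $c_{s_0,\mu_0}$ has a $B$-metric. Then $B$ has arbitrarily small thin neighbourhoods $B'$ in $W_t$ for which there is a continuous family of $B'$-metrics for all $(s,\mu)$ near $(s_0,\mu_0)$.*

*(c) For all sufficiently small $r$, the class $[g']$ has a $T^+$-metric on every slice.*

*Proof.* (a) Fill in the finitely many additional punctures by Lemma 2.2.

(b) Let $\gamma\in c$ have the volume form of $g'$. Write the given metric as $\varphi^2\gamma$, and write $c_{\rm cyl}=\varphi_{\rm cyl}^2\gamma$. Choose a small $B'$ and a cutoff $\xi$ equal to $1$ near $B'$, supported where the family is compatible. Arrange that in $W_{s_0,t}$ the support of $\xi$ lies where $\varphi=\varphi_{\rm cyl}$, and contains no tips outside $B$.

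Extend $\varphi$ from $W_{s_0,t}\cap\operatorname{supp}(1-\xi)$ to nearby slices, and use the factor $\xi\varphi_{\rm cyl}+(1-\xi)\varphi$. The set $W_t\cap\operatorname{supp}(1-\xi)$ is compact, and for $s$ near $s_0$ its intersection with $\operatorname{supp}\xi$ contains no tips. So the metric is PIC there for nearby parameters. Elsewhere it is cylindrical.

(c) Let $\chi=\chi(\sigma)$ increase from $0$ to $1$ on $[5\Lambda,6\Lambda]$, and consider $(1+\varepsilon\chi/\rho)^2g'$ on $W$. Where $\chi$ is locally constant on the slice, this is PIC by Lemma 2.1. By Proposition 4.1(4), all other points lie in a compact set without tips. So we can fix $\varepsilon>0$ for which the metric is PIC everywhere.

On $\{\sigma\ge6\Lambda\}$ this metric is $(\varepsilon+\rho)^2[g']_{\rm cyl}$. Let $u$ be $g'$-arclength normal to the leaves. The bound on $\rho^2|\mathrm{Rm}_{g'}|$ bounds $\rho_u$ and $\rho\rho_{uu}$. Hence the first two derivatives of $\rho$ in the cylinder metric are $O(\rho)$.

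On $\{\sigma\ge6\Lambda\}$ replace $\rho$ by $\eta(\rho/r)\rho$, where $\eta$ increases from $0$ to $1$ on $[3,4]$. The result is smooth by Proposition 4.1(4). Where it has changed, the factor is $\varepsilon+O(r)$ in $C^2$, so it is PIC for $r\ll\varepsilon$. Divide the metric by $\varepsilon^2$, and fill in the punctures outside $T^+$ by Lemma 2.2. ∎

Fix such an $r$. A *homotopy at time $t$* is a smooth $G$-invariant family $c_\mu$, $\mu\in[0,1]$, of conformal classes on the slices of $Y_t$ such that:

- $c_0=[g']$ and $c_1$ is LCF;
- $c_\mu=[g']$ on a fixed neighbourhood of $V_1$;
- every $c_{s,\mu}$ is LCF when $g_s$ is standard.

A family is *$B$-good* if it is compatible on a fixed neighbourhood of $B$ and every $c_{s,\mu}$ has a $B$-metric.

**Lemma 5.2.** *If there is a $T$-good homotopy at time $t$, then there is a $T^+$-good one.*

*Proof.* We work in $Y_t$. Choose a closed invariant neighbourhood $V'$ of $V_1$ that is a union of components and near which $c_\mu=[g']$. Put $B_0=T\cup(T^+\cap V')$. Metrics can be chosen component by component, so the homotopy is $B_0$-good by Lemma 5.1(c).

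Reparametrize so that $c_\mu=[g']$ for $\mu\le\frac12$. The first half of the homotopy is then $T^+$-good.

Let $P$ be the closure of the set of tips in $T^+\setminus B_0$. It is compact and misses $V_1$, and $T^+=B_0\cup D_r(P)$. Choose a compact invariant neighbourhood $P'$ of $P$ in the set of tips, missing $V_1$, on which $6\Lambda<\sigma<9\Lambda$. For $p\in P'$, each of $B_0$ and $T^+$ meets $D_{2r}(p)$ either in $D_r(p)$ or not at all.

Put $\lambda(p,\mu)=\lambda_1(p)\lambda_2(\mu)$. Here $\lambda_1$ is an invariant cutoff supported in $P'$ and equal to $1$ near $P$, while $\lambda_2(0)=0$ and $\lambda_2=1$ on $[\frac12,1]$.

**Straightening.** On each $D_r(p)$, replace $c_\mu$ by the class $c_\mu^{\lambda(p,\mu)}$ of Lemma 2.3. By $O(n)$-equivariance this is well defined and $G$-invariant. We claim that, for small $\varepsilon$, the first half remains $T^+$-good and the second half remains $B_0$-good.

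Let $B$ be the relevant set. If $D_r(p)\subset B$, then the discs about nearby tips lie in the neighbourhood where the family is compatible. So Lemma 2.3(b) preserves compatibility near $B$.

By Lemma 5.1(b), the parameters $(s,\mu)$ are covered by finitely many compact sets, each carrying continuous $B'$-metrics for some $B'\supset B$. Only finitely many tips of $P'$ lie over each $s$. So we may arrange that, over each compact set, every disc $D_r(p)$ with $p\in P'$ either lies in the interior of $B'$ or misses $B'$. On discs of the first kind, use the cylindrical metric of the new class. On discs of the second kind, use Lemma 2.3(c). One choice of $\varepsilon$ works for all the compact sets, and Lemma 5.1(a) proves the claim.

**Expanding.** For $\mu\ge\frac12$, the class is now Euclidean in the charts near $P$. By Lemma 2.2 the second half is $(B_0\cup P)$-good. By Lemma 5.1(a), (b) and compactness, it is $(B_0\cup D_{\varepsilon'}(P))$-good for some $\varepsilon'>0$.

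Choose radial diffeomorphisms $\Psi_\lambda$ of $D_{2r}$, equal to the identity near the boundary, such that
$$\Psi_0=\mathrm{id},\qquad|\Psi_\lambda(x)|\le|x|,\qquad\Psi_1(D_r)\subset D_{\varepsilon'}.$$
Pull the family back by $\Psi_{\lambda(p,\mu)}$. These maps preserve the spherical structure. They send $T^+$ into $T^+$ for $\mu\le\frac12$, and into $B_0\cup D_{\varepsilon'}(P)$ for $\mu\ge\frac12$. So the result is $T^+$-good.

Both operations preserve the LCF property, and change nothing at $\mu=0$ or near $V_1$. ∎

**Lemma 5.3.** *There is $\tau>0$ such that, whenever $t'\ge0$ and $0<t-t'\le\tau$, a $T^+$-good homotopy at time $t$ yields a $T$-good homotopy at time $t'$.*

*Proof.* Choose $\Lambda_1$ with $W\setminus T\subset\{\sigma<\Lambda_1\}$. By compactness, we can choose $\tau$ so that the flow $\Phi_\theta$ of $X$ is defined on $\{\sigma\le4\Lambda_1\}$ for $0\le\theta\le\tau$, and so that those trajectories which start in $T$ stay in $U\cap\{\sigma>7\Lambda\}$. Since $f$ decreases along them,
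$$\Phi_\theta\big(T\cap\{\sigma\le4\Lambda_1\}\big)\subset T^+\cup(U\cap\operatorname{int}V_1). \tag{5.1}$$

On $Y_{t'}\cap\{\sigma<4\Lambda_1\}$, let $\tilde c_\mu$ be the path $\Phi_\theta^*[g']$, $0\le\theta\le t-t'$, followed by the path $\Phi_{t-t'}^*c_\mu$. Parametrize it smoothly by $[0,1]$. By (5.1), it is compatible near $T$. By Proposition 4.1(2), it equals $[g']$ near $V_1$.

Let $\chi=\chi(\sigma)$ decrease from $1$ to $0$ on $[2\Lambda_1,3\Lambda_1]$, and put
$$c'_\mu(y)=\tilde c_{\chi(y)\mu}(y),$$
extended by $[g']$. Compatibility is a condition on each leaf, and $\chi$ is constant on leaves. So $c'_\mu$ is compatible near $T$. It also equals $[g']$ near $V_1$. Hence it is LCF near $T\cup V_1$, while near every other point $\chi=1$. So $c'$ is a homotopy at time $t'$.

It remains to find $T$-metrics. Fix $(s,\mu)$. On $W_{s,t'}\cap\{\sigma<2\Lambda_1\}$ we have $c'_{s,\mu}=\Phi_\theta^*c^*$, where $c^*$ is either $[g']$ or a member of the given homotopy. In both cases $c^*$ has a $T^+$-metric $h$. Extend $h$ to the components in $\operatorname{int}V_1$, using $[g']_{\rm cyl}$ on those contained in $U$ and $g'$ on the others.

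By (5.1), $\Phi_\theta^*h$ equals $c'_{\rm cyl}$ near $T$, so it extends by $c'_{\rm cyl}$ over the rest of $T$. It has finitely many punctures outside $T$, each with a cylindrical end. Lemma 2.2 fills them in. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** For large $t$ the set $Y_t$ is empty, so there is a $T$-good homotopy at that time. Apply Lemmas 5.2 and 5.3 alternately. After finitely many steps we have a $T$-good homotopy $c_{s,\mu}$ at time $0$.

At that time $T$ and $V_1$ are empty. So each $c_{s,\mu}$ contains a PIC metric $\varphi^2\gamma_{s,\mu}$ on $M$, where $\gamma_{s,\mu}$ is the representative with the volume form of $g_s$. The same $\varphi$ works for nearby parameters. By Lemma 2.1, a partition of unity on $K\times[0,1]$ and averaging over $G$ give invariant PIC factors $\varphi_{s,\mu}$ that depend continuously on $(s,\mu)$.

Since $\gamma_{s,0}=g_s$, we precede this homotopy by the linear interpolation of factors from $1$ to $\varphi_{s,0}$. Everything descends from the cover chosen in Section 3. ∎

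**Proof of Theorem B.** Let $\mathcal F\subset\mathcal P^G(M)$ be the subspace of LCF metrics. We assign to each $h\in\mathcal F$ a standard metric in $[h]$.

Suppose $\pi_1(M)$ is finite. By Kuiper's theorem [Ku], the universal cover is conformal to $S^n$. Among the metrics of curvature $1$ in its conformal class, exactly one gives the volume measure of $h$ centre of mass zero [DE]. Take that metric.

Suppose $\pi_1(M)$ is virtually $\mathbb Z$. A closed LCF manifold with virtually nilpotent holonomy is finitely covered, conformally, by a sphere, a flat torus or a Hopf manifold [Go]. So the universal cover is conformal to the cylinder. Every conformal automorphism of the cylinder is an isometry, so $[h]$ contains a unique standard metric.

In both cases the assignment commutes with diffeomorphisms and fixes standard metrics. It is continuous, because normalized developing maps and conformal barycentres depend continuously on the data. By Lemma 2.1, linear interpolation of conformal factors gives a strong deformation retraction of $\mathcal F$ onto $\mathcal S^G(M)$.

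Now let $k\ge0$, and take a map $(D^k,\partial D^k)\to(\mathcal P^G(M),\mathcal S^G(M))$. Theorem A deforms it into $\mathcal F$ while keeping $\partial D^k$ in $\mathcal F$. So it is trivial relative to $\mathcal F$, and hence relative to the deformation retract $\mathcal S^G(M)$. ∎

**Proof of Theorem C.** We begin with three observations.

(i) Each neck of a neck system may be replaced by two parallel necks at opposite levels. After surgery this only adds pieces $S^n/\Gamma_i$ with linear actions. So a system can be chosen to miss a given finite set, and so that no element of $G$ exchanges the two sides of a neck.

(ii) If some surgery on a $G$-orbifold yields a $G$-standard orbifold, then the original orbifold is $G$-standard. Indeed, by (i) the second neck system can be chosen to miss the new cone points. After shrinking the cones radially it misses the cones, and we take the union of the two systems.

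(iii) Let $\Omega$ be a compact invariant domain in a slice, bounded by two-sided leaves. Write $\hat\Omega$ for the orbifold obtained by coning off these leaves. By uniqueness of equivariant collars, it is well defined up to equivariant diffeomorphism. If $\Omega\subset U$, then $\hat\Omega$ has an invariant standard metric. Indeed, a closed component without tips carries $[g']_{\rm cyl}$. For any other component, attach half-cylinders to the boundary of $[g']_{\rm cyl}$ and compactify conformally. This identifies the coned-off component with some $S^n/\Gamma$, and a compact group of conformal maps of $S^n$ preserves a round metric.

Now work on the cover of Section 3, with $K$ a point. The step $\tau$ in Lemma 5.3 can be chosen uniformly for $r$ in a compact interval. Fix times $0=t_0<\dots<t_m$ with gaps at most $\tau$ and $Y_{t_m}=\emptyset$. Then choose $r$ to be a regular value of $f$ at all these times.

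Let $\Omega_j$ and $\Omega_j^+$ be the closures of $W_{t_j}\setminus T$ and $W_{t_j}\setminus T^+$. They are compact domains bounded by two-sided leaves. They differ by finitely many discs with linear actions, so $\hat\Omega_j\cong\hat\Omega_j^+$ equivariantly.

Suppose $\hat\Omega_{j+1}$ is $G$-standard. The flow of $X$ maps $\Omega_j$ equivariantly onto a domain $\Omega'$ at time $t_{j+1}$, preserving the metrics of the boundary leaves. Since $Xf<0$, the boundary of $\Omega'$ lies in $\operatorname{int}T^+\cup\operatorname{int}V_1$, so it misses $\Omega^+_{j+1}$. Cutting $\Omega'$ along $\partial\Omega_{j+1}^+$ therefore gives:

- an invariant union of components of $\Omega_{j+1}^+$;
- domains contained in $U$;
- round components.

By (ii) and (iii), $\hat\Omega_j$ is $G$-standard. Since $\Omega_m$ is empty, backward induction shows that $\Omega_0$, the whole cover, is $G$-standard.

Finally, choose the neck system so that no element exchanges the sides of a neck. Then the system and the standard metric descend to the quotient by any finite normal subgroup. Apply this to the group of all lifts of elements of $H$. ∎

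**Proof of Corollary D.** The standard metrics on $S^n$ form the space $\mathrm{Diff}(S^n)/O(n+1)$, which is homotopy equivalent to $\mathrm{Diff}(D^n\ \mathrm{rel}\ \partial)$. For $n\ge5$ its components correspond to $\Theta_{n+1}$ by the theorems of Smale and Cerf [Ce], and $|\Theta_7|=28$ [KM]. With Theorem B this proves part 1.

For part 2, Theorem B and obstruction theory deform the given fibrewise metric to a fibrewise round one. This reduces the structure group to $O(n+1)$.

Part 3 holds because $\mathcal S^G(S^n)$ is nonempty by Theorem B.

Part 4 follows from Theorem B and de Rham's theorem that diffeomorphic spherical space forms are isometric [dR]. ∎
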